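\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{On Algebraic Relations for Webs of Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the algebraic relations that arbitrary first integrals of a
holomorphic web can satisfy. The dimension, the number of foliations and their
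codimensions are unrestricted. If the web has no abelian relation, the number of
independent algebraic relations is at most the number of linear relations among
the conormal spaces. Otherwise it is unbounded. If no two foliations share a
first integral, all the extra relations hold among functions built from abelian
relations by algebraic operations, quadratures, exponentials and abelian
functions. As applications, we obtain a Gronwall-type uniqueness theorem in all
dimensions and codimensions and a nonlinear converse of Abel's theorem.
\end{abstract}

\section{Introduction}

Let $W$ be a $d$-web on an $n$-dimensional complex manifold, given by
submersions $u_i$ with values in $\C^{q_i}$. Many problems of web geometry lead
to a system of functional equations
\begin{equation}\label{system}
P\bigl(f_1(u_1),\dots,f_d(u_d)\bigr)=0,
\end{equation}
where $P$ is a tuple of polynomials and each $f_i$ is a tuple of unknown
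functions. Often the $u_i$ are unknown as well. Abelian relations are the
additive case of (\ref{system}). Algebraic addition theorems are the case
$u_3=u_1+u_2$. A linearization of a planar $3$-web is a solution of
$\det(f_1,f_2,f_3)=0$.

Uniqueness problems ask whether one web can carry two independent systems of
this kind. The best known is Gronwall's conjecture \cite{Gr} that a
nonparallelizable planar $3$-web has at most one linearization up to projective
transformations. Grifone, Muzsnay and Saab \cite{GMS} and Goldberg and Lychagin
\cite{GL} gave the bound $15$ by explicit compatibility computations. Wang
\cite{Wa} and Agafonov \cite{A1,A2} proved special cases; see \cite{A2} for the
earlier work of Bol, Bor\r{u}vka and Vaona. In higher dimensions, Hwang
\cite{Hw} proved that local equivalences between webs formed by algebraic
families of curves are algebraic under two nonintegrability conditions. For the
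additive equation, Fazoli and Pereira \cite{FP} recently proved that abelian
relations are Liouvillian.

Each of these results concerns one type of equation. Here we treat all systems
(\ref{system}) at once. Let $c$ be the number of linear relations among the
conormal spaces of $W$, so that $c=q_1+\dots+q_d-n$ when these spaces span. A
system of $c$ equations can hold for a trivial reason: take arbitrary analytic
submanifolds of dimensions $q_i$ in affine spaces, and cut their product by $c$
polynomial equations. We show that everything beyond this comes from abelian
relations $h_1(u_1)+\dots+h_d(u_d)=\mathrm{const}$. More precisely:

\begin{enumerate}
\item[(i)] A web carries more than $c$ independent algebraic relations if and
only if it has an abelian relation (Theorem \ref{rankzero}). No general position
is assumed, and the functions need not satisfy any differential equation.

\item[(ii)] Suppose that no two foliations share a first integral, and let $r$
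be the dimension spanned by the abelian relations at a generic point. Then all
algebraic relations, except at most $c-r$, follow from relations among
\emph{classical} functions. These are the functions obtained from the components
of abelian relations by algebraic operations, quadratures, exponentials and
abelian functions. This is our main result (Theorem \ref{main}).
\end{enumerate}

We apply (i) to the Gronwall problem in arbitrary dimension and codimension.
Suppose that a web has no abelian relation and that any $d-1$ of its conormal
spaces span. Then its realization by algebraic leaves is unique up to an
algebraic map, although the families of leaves may be transcendental (Theorem
\ref{algebraic}). For linear leaves the map is projective as soon as one family
is Zariski dense (Theorem \ref{projective}). The analytic case of Gronwall's
conjecture is a short corollary. In addition, we show that the additive relation
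in the converse of Abel's theorem can be replaced by any algebraic relation
(Theorem \ref{abel}).

The use of Lie derivatives of K\"ahler differentials goes back to Ax \cite{Ax},
and (i) and (ii) are statements of Ax--Schanuel type. The closest earlier
results of this type that we know, those of \cite{BCFN}, concern solutions of a
given algebraic connection. The argument of Proposition \ref{nilpotent} is a
dual form of the commutator argument for subdirect products of groups (see
\cite{BHMS}). The abelian relations in (ii) are produced from the higher
Albanese maps of Hain and Zucker \cite{HZ}. We use none of the computations of
\cite{GMS,GL}.

\section{Basic Constructions}

\subsection{Webs and Abelian Relations}

We work in the holomorphic category; real-analytic webs are covered by
complexification. Let $M$ be a ball in $\C^n$. A \emph{$d$-web} $W$, $d\geq2$,
is any family of $d$ foliations given by submersions $u_i:M\to\C^{q_i}$,
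$q_i\geq1$. To \emph{shrink} $M$ means to replace it by a smaller ball, not
necessarily concentric. We assume that each $u_i$ extends to a coordinate system
on $M$.

Let $F$ be the field of meromorphic functions on $M$, and let $T$ and $T^*$ be
the $F$-spaces of meromorphic vector fields and $1$-forms. The $i$-th foliation
has a tangent space $T_i\subset T$, a conormal space $T_i^\perp\subset T^*$, and
a field of first integrals
\[
K_i=\{h\in F:\ Xh=0\text{ for all }X\in T_i\}.
\]
Put
\[
\mathcal C=\Bigl\{(\nu_i)\in\bigoplus T_i^\perp:\ \sum\nu_i=0\Bigr\},
\qquad c=\dim_F\mathcal C .
\]

An \emph{abelian relation} is an identity $h_1+\dots+h_d=\mathrm{const}$ on some
ball in $M$, where the \emph{components} $h_i$ are holomorphic first integrals
of the respective foliations, not all constant. Thus in every codimension we
mean relations among closed $1$-forms. The web has \emph{rank zero} if there is
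no abelian relation. We denote by $r$ the largest dimension of a subspace of
$\mathcal C$ spanned, on some ball, by the tuples $(dh_1,\dots,dh_d)$ of abelian
relations.

The foliations are \emph{pairwise independent} if no two of them have a common
nonconstant first integral on any ball. By the Frobenius theorem, $T_i$ and
$T_j$ then generate $T$ under brackets for $i\neq j$. This holds for transversal
foliations and for distinct foliations of codimension one. It also holds for
every web of rank zero, since a common first integral gives the relation
$h-h=0$.

\subsection{The Defect}

All subfields of $F$ are assumed to contain $\C$. For finitely generated fields
$k_i\subset K_i$, we call
\[
\df(k)=\sum_i\trdeg k_i-\trdeg(k_1\cdots k_d)
\]
the \emph{defect} of $k=(k_1,\dots,k_d)$. If $k_i$ is generated by the tuple
$f_i(u_i)$, this is the number of independent equations (\ref{system}), not
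counting those that involve only one $f_i$.

A finitely generated subfield of $F$ is the function field of a smooth affine
variety $Y$, which we call a \emph{model}. We may replace $Y$ by any affine open
subset. After shrinking $M$, there is a holomorphic map $f:M\to Y$, and the
image of every ball is Zariski dense. A holomorphic germ on $Y$ is
\emph{algebraic} if it is algebraic over $\C(Y)$. The zeros of a nonzero
algebraic germ lie in a proper subvariety. Hence an algebraic germ at a point of
$f(M)$ that vanishes along $f$ is zero.

\medskip
\textbf{Example 1} For a linear planar $3$-web, let $k_i$ be generated by the
coefficients of the $i$-th line through a variable point. The three lines are
concurrent, so $\df(k)\geq1=c$.

\medskip
\textbf{Example 2} Let $h_1+\dots+h_d=0$ with $h_1$ nonconstant, and let
$\lambda_1,\dots,\lambda_m$ be linearly independent over $\Q$. Put
$k_i=\C(e^{\lambda_1h_i},\dots,e^{\lambda_mh_i})$. Then $\trdeg k_1=m$ and
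$k_1\subset k_2\cdots k_d$, so $\df(k)\geq m$.

\section{Calculus of K\"ahler Differentials}

\subsection{The Obstruction Module}

Let $\Omega$ be the space of K\"ahler differentials of the abstract field $F$
over $\C$. We write $\delta$ for the differential of the complex
$\Lambda^\bullet_F\Omega$, and keep $d$ for the analytic differential. For a
subfield $k$, let $\Omega_k$ be the set of sums $\sum a\,\delta b$ with
$a,b\in k$. In characteristic zero, its span $F\Omega_k$ is isomorphic to
$F\otimes_k\Omega_{k/\C}$ and has dimension $\trdeg k$. Thus $\Omega_k$ is the
space of rational $1$-forms on a model of $k$, and $\delta$ is their exterior
derivative. For the same reason, shrinking $M$ preserves linear independence in
$\Omega$.

It follows that $\df(k)=\dim_FR(k)$, where
\[
R(k)=\Bigl\{(\xi_i)\in\bigoplus F\Omega_{k_i}:\ \sum\xi_i=0\Bigr\}.
\]
Let $\pi:\Omega\to T^*$ be the map $a\,\delta b\mapsto a\,db$. Put
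\[
N=\ker\pi,\qquad N_i=N\cap F\Omega_{K_i},\qquad
Q=\Bigl\{(\xi_i)\in\bigoplus N_i:\ \sum\xi_i=0\Bigr\}.
\]
We call $Q$ the \emph{obstruction module}. There is an exact sequence
\begin{equation}\label{exact}
0\longrightarrow Q\cap R(k)\longrightarrow R(k)\overset{\pi}{\longrightarrow}\mathcal C.
\end{equation}
In particular, $Q=0$ implies $\df(k)\leq c$ for all $k$.

\subsection{The Covariant Derivative}

A field $X\in T$ is a derivation of $F$. It acts on $\Lambda^\bullet_F\Omega$ by
the Lie derivative $L_X=i_X\delta+\delta i_X$, so that
$L_X(a\,\delta b)=(Xa)\,\delta b+a\,\delta(Xb)$. The space $N$ is the
annihilator of $T$. Hence it is stable under $L_X$, and $L_{aX}=aL_X$ on $N$.
Therefore $N$ is a left module over the ring
$D=F[\partial_1,\dots,\partial_n]$ of differential operators.

Take coordinates $(u,y)$ with $u=u_i$. The space $N_i$ is spanned over $F$ by
the elements
\[
\varepsilon(h)=\delta h-\sum_a\frac{\partial h}{\partial u^a}\,\delta u^a,\qquad h\in K_i,
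\]
and
\begin{equation}\label{epsilon}
L_{\partial/\partial u^a}\,\varepsilon(h)=\varepsilon\Bigl(\frac{\partial h}{\partial u^a}\Bigr),
\qquad L_X\,\varepsilon(h)=0\quad(X\in T_i).
\end{equation}
So $N_i$ and $Q$ are $D$-modules.

\begin{lemma}\label{finite}
If the foliations are pairwise independent, then every element of $Q$ generates
a $D$-module of finite dimension over $F$.
\end{lemma}

\begin{proof}
We use characteristic varieties in the spectrum of the polynomial ring
$\operatorname{gr}D=\operatorname{Sym}_FT$. Let $(\xi_i)\in Q$. By
(\ref{epsilon}), $D\xi_i$ lies in a finite sum of quotients of $D/DT_i$. So its
characteristic variety lies in the zero set of $T_i$. Moreover,
$D\xi_i\subset\sum_{j\neq i}D\xi_j$. Hence the prime ideal $\mathfrak p$ of any
component of this variety contains $T_i$ and some $T_j$, $j\neq i$.

By Gabber's theorem \cite{Ga}, the radical ideal of the characteristic variety
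of a finitely generated $D$-module is closed under the Poisson bracket. So is
$\mathfrak p$. Indeed, take $g\notin\mathfrak p$ vanishing on the other
components; then $\{ag,bg\}\equiv g^2\{a,b\}\pmod{\mathfrak p}$ for
$a,b\in\mathfrak p$. On $T$ the Poisson bracket is the Lie bracket, so
$\mathfrak p\supset T$. Thus the characteristic variety is at most the origin,
and $\dim_FD\xi_i<\infty$ for each $i$.
\end{proof}

\section{Structure Equations}

In this section the foliations are pairwise independent. Call $\eta\in N$
\emph{flat} if $L_X\eta=0$ for all $X\in T$. Let $H$ be the $\C$-space of flat
elements, and put $H_i=H\cap N_i$. As for any connection, the map
$F\otimes_\C H\to N$ is injective. After shrinking $M$, any $D$-module of finite
dimension over $F$ has a flat basis.

\begin{lemma}\label{flat}
\begin{enumerate}
\item[$(i)$] $H_i\subset\Omega_{K_i}$.
\item[$(ii)$] If $\eta\in H_i$, then $\delta\eta\in\Lambda^2_\C H_i$ after
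shrinking $M$.
\item[$(iii)$] $H_i\cap H_j=0$ for $i\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\eta=\sum c_a\varepsilon(h_a)$ with independent $\varepsilon(h_a)$.
By (\ref{epsilon}), flatness gives $Xc_a=0$ for $X\in T_i$.

(ii) For $X\in T$ we have $i_X\delta\eta=L_X\eta=0$. Together with (i), this
gives $\delta\eta\in\Lambda^2_FN_i$. Write $\delta\eta=\sum e_a\wedge e_a'$,
where the $e_a,e_a'$ form a basis of a subspace $S\subset N_i$. Reducing the
equation $L_X\delta\eta=0$ modulo $\Lambda^2S$, we get $L_XS\subset S$. After
shrinking, $S$ has a flat basis. In this basis the flat form $\delta\eta$ has
constant coefficients.

(iii) Let $0\neq\eta\in H_i\cap H_j$. By (i),
$\eta\in\Omega_{k_i}\cap\Omega_{k_j}$ for some finitely generated
$k_i\subset K_i$ and $k_j\subset K_j$. Choose a model $V$ of $k_ik_j$ with
submersions to models of $k_i$ and $k_j$. The vector fields $X$ on $V$ with
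$i_X\eta=0$ and $L_X\eta=0$ form a Lie algebra. It contains the fields tangent
to the fibers of either submersion. So these fields generate an involutive
distribution $\mathcal D$ of rank $m<\dim V$, and we may assume that the rank is
constant.

Near a point $v$ of the image of $M$, choose algebraic coordinates adapted to
each submersion. The vertical coordinate fields have algebraic flows. Some
composition $\Phi(t,\cdot)$ of $m$ of these flows is such that
$t\mapsto\Phi(t,v)$ has rank $m$ at a small $t_0$. Indeed, a submanifold of
dimension less than $m$ cannot be tangent to all the fields, so one more flow
raises the rank. Let $\Sigma$ be an algebraic transversal to $\mathcal D$ at
$v$. Then $\Phi$ restricts to an algebraic local biholomorphism of
$\C^m\times\Sigma$ at $(t_0,v)$. So the projection to $\Sigma$ along
$\mathcal D$ is algebraic on an open set, and hence near $v$.

A coordinate of this projection is a nonconstant algebraic germ that is constant
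on the fibers of both submersions. Its pullback to $M$ is a nonconstant common
first integral, a contradiction.
\end{proof}

For a $\C$-linear form $\theta$ on $H$, put $A_\theta\eta=i_\theta\delta\eta$
whenever $\delta\eta\in\Lambda^2_\C H$. On tuples, $A_\theta$ acts
componentwise. If $\delta\eta\in\Lambda^2_\C H_i$, then $A_\theta\eta$ lies in
$H_i$ and depends only on $\theta|_{H_i}$.

\begin{proposition}\label{nilpotent}
Let $Q_0\subset Q$ be a finite-dimensional subspace. After shrinking $M$, there
is a finite-dimensional $\C$-space $\rho\subset Q\cap\bigoplus H_i$ such that
$Q_0\subset F\rho$, all $A_\theta$ map $\rho$ to itself, and any product of
$d-1$ of them vanishes on $\rho$.
\end{proposition}

\begin{proof}
By Lemma \ref{finite}, after shrinking we have $Q_0\subset F\rho_0$ for a
finite-dimensional $\rho_0\subset Q\cap\bigoplus H_i$. Given $\rho_m$, shrink
$M$ as in Lemma \ref{flat}(ii), and let $\rho_{m+1}$ be spanned by all
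$A_\theta\rho_m$. This is again a finite-dimensional subspace of
$Q\cap\bigoplus H_i$, and later shrinking does not change it. It suffices to
show that $\rho_{d-1}=0$, for then we can take $\rho=\rho_0+\dots+\rho_{d-2}$.

Let $\eta\in\rho_0$ and $\zeta=A_{\theta_d}\cdots A_{\theta_2}\eta$. By Lemma
\ref{flat}(iii), for each $j\geq2$ there is a form $\theta_j'$ that equals
$\theta_j$ on $H_1$ and vanishes on $H_j$. The tuple
$\zeta'=A_{\theta'_d}\cdots A_{\theta'_2}\eta$ has the same first component as
$\zeta$. For $j\geq2$, its $j$-th component is killed by $A_{\theta_j'}$. The
components of $\zeta'$ add up to zero, so $\zeta_1=0$. The same argument applies
to the other components.
\end{proof}

Let $P_i\subset H_i$ be the $i$-th projection of $\rho$. A bivector lies in the
exterior square of the span of its contractions. Therefore
\begin{equation}\label{coalgebra}
\delta P_i\subset\Lambda^2P_i,\qquad P_i\subset\sum_{j\neq i}P_j .
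\end{equation}
Since $\delta^2=0$, the dual space $\fn_i=P_i^*$ is a Lie algebra. Up to sign,
the $A_\theta$ give its coadjoint action, so $\fn_i$ is nilpotent of class less
than $d$. The tautological form $\omega_i\in P_i\otimes\fn_i$ satisfies
$\delta\omega_i+\frac12[\omega_i,\omega_i]=0$. In a basis of $P_i$ adapted to a
central series, these \emph{structure equations} read
\begin{equation}\label{triangular}
\delta\eta^a\in\Lambda^2\langle\eta^1,\dots,\eta^{a-1}\rangle .
\end{equation}

\section{Webs of Rank Zero}

We recall two facts about a smooth connected affine variety $Y$. First, a closed
regular $1$-form with zero periods is the differential of a regular function
\cite{Gro}. Second, every quotient of the mixed Hodge structure $H_1(Y,\Q)$ is
induced by a morphism from $Y$ to a semiabelian variety, namely to a quotient of
its generalized Albanese variety \cite[III, 10.1]{De}. A morphism to a
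semiabelian variety is constant if it is zero on $H_1(\cdot,\Q)$. On a product,
it is a sum of morphisms defined on the factors.

\begin{theorem}\label{rankzero}
For an arbitrary web $W$, the following conditions are equivalent:
\begin{enumerate}
\item[$(i)$] $W$ has rank zero;
\item[$(ii)$] $Q=0$ on every ball in $M$;
\item[$(iii)$] $\df(k)\leq c$ for all systems $k$ on all balls in $M$;
\item[$(iv)$] the defects of these systems are bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (ii)$\Rightarrow$(iii) follows from (\ref{exact}),
(iii)$\Rightarrow$(iv) is clear, and (iv)$\Rightarrow$(i) is Example 2.

Suppose that $W$ has rank zero and $Q\neq0$. The foliations are pairwise
independent, so Proposition \ref{nilpotent} gives a nonzero $(\eta_i)\in\rho$
killed by all $A_\theta$. Thus
\[
\eta_i\in\Omega_{K_i},\qquad\delta\eta_i=0,\qquad\pi(\eta_i)=0,\qquad\sum\eta_i=0 .
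\]
Choose models $Y_i$ of subfields of $K_i$ on which the $\eta_i$ are regular, and
a model $V\to\prod Y_i$ of their compositum. If $\eta_i$ has zero periods, then
$\eta_i=\delta h$. In this case $dh=\pi(\eta_i)=0$, so $h$ is constant and
$\eta_i=0$. Hence some $\eta_i$ has a nonzero class, and
$\bigoplus H^1(Y_i,\C)\to H^1(V,\C)$ is not injective.

So the cokernel of $H_1(V,\Q)\to H_1(\prod Y_i,\Q)$ is nonzero. It defines a
nonconstant morphism $\sum\varphi_i:\prod Y_i\to G$ to a semiabelian variety,
which is constant on $V$. The image of $M$ is Zariski dense in each $Y_i$, so
some $\varphi_i$ is nonconstant on $M$. A suitable coordinate of
$\sum\log\varphi_i=\mathrm{const}$ is then an abelian relation, a contradiction.
\end{proof}

\section{Webs of Positive Rank}

In this section the foliations are again pairwise independent.

\subsection{Classical First Integrals}

We call a subfield of $K_i$ \emph{classical} if it is obtained from $\C$ by
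finitely many steps, each of which adjoins to the current field $e$ one of the
following:
\begin{enumerate}
\item[(a)] the $i$-th component of an abelian relation;
\item[(b)] a function algebraic over $e$;
\item[(c)] a function $h$ with $dh=\sum a_m\,db_m$, where $a_m,b_m\in e$;
\item[(d)] the affine coordinates of $\exp_G(h_1,\dots,h_g)$, where $G$ is a
semiabelian variety of dimension $g$ and $h_m\in e$.
\end{enumerate}
Elements of classical fields are also called classical. Step (d) covers
exponentials and abelian functions. A compositum of classical subfields of $K_i$
is classical. If the $i$-th components of all abelian relations are constant,
then $\C$ is the only classical subfield of $K_i$.

\subsection{Higher Albanese Maps}

For a mixed Hodge structure $S$, put $\fq(S)=\bigoplus_{p<0}I^{p,q}$, where
$S_\C=\bigoplus I^{p,q}$ is Deligne's splitting \cite[II, 1.2]{De}. This is an
exact functor, and $\fq(S)$ is a complement to the step $\mathrm{Fil}^0$ of the
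Hodge filtration.

Let $(Y,y_0)$ be a smooth connected pointed variety. Let $U$ be the unipotent
completion of $\pi_1(Y,y_0)$, truncated at nilpotency class $d$, and let
$\fu(Y)$ be its Lie algebra. We use the following results of Morgan, Hain and
Zucker (\cite{Ha}, \cite[\S\S4--5]{HZ}; see also \cite{Ro}).

\begin{enumerate}
\item[(H1)] $\fu(Y)$ has a functorial mixed Hodge structure over $\Q$. The
bracket is a morphism, and the abelianization is $H_1(Y,\Q)$.

\item[(H2)] The higher Albanese map lifts to a functorial holomorphic germ
$(Y,y_0)\to U_\C/\exp\mathrm{Fil}^0$. In the exponential chart it is a germ
\[
a_Y:(Y,y_0)\to\bigl(\fq(\fu(Y)),0\bigr),
\]
and $a_{Y'}\circ g=g_*a_Y$ for pointed morphisms $g:Y\to Y'$. The image of $a_Y$
in $\fq(H_1(Y,\Q))$ is the logarithm of the usual Albanese map.

\item[(H3)] This germ is the period map of the canonical variation on the
truncated path spaces, which is unipotent and admissible. In particular, its
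flat bundle is an algebraic unipotent connection with algebraic Hodge
subbundles.
\end{enumerate}

By (H3), there is an algebraic frame near $y_0$ in which the connection matrix
is strictly triangular. So a flat frame is found by successive quadratures. The
germ $a_Y$ is an algebraic function of the Hodge flag written in that frame.
Consequently:

\begin{enumerate}
\item[(H4)] For any holomorphic germ $g:(M,x_0)\to(Y,y_0)$, the coordinates of
$a_Y\circ g$ are obtained from those of $g$ by steps (b) and (c).
\end{enumerate}

\subsection{Descent of the Structure Equations}

\begin{proposition}\label{descent}
Let $\rho$ be as in Proposition $\ref{nilpotent}$, and let $e_i\subset K_i$ be
classical fields. After shrinking $M$, there are classical fields
$e_i'\supset e_i$ such that $P_i\subset F\Omega_{e_i'}$ for all $i$.
\end{proposition}

\begin{proof}
Choose finitely generated $l_i\subset K_i$ with $P_i\subset\Omega_{l_i}$. Among
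all smaller balls and all classical $e_i'\supset e_i$, make a choice that
minimizes $\sum\trdeg(l_ie_i'/e_i')$. Replace $l_i$ by $l_ie_i'$. Then, on any
smaller ball,
\begin{equation}\label{minimal}
\text{a classical element of $K_i$ algebraic over $l_i$ is algebraic over $e_i'$,}
\end{equation}
since otherwise adjoining a classical field containing it would lower the sum.

Choose models $V$, $Y_i$, $B_i$ of $l_1\cdots l_d$, $l_i$, $e_i'$, with smooth
morphisms $V\to Y_i\to B_i$, such that the forms of $P_i$ are regular on $Y_i$.
Let $f_i:M\to Y_i$ be the natural maps. As base points we take the images of a
point $x_0\in M$.

Let $\fh$ be the image of $\fu(V)$ in $\bigoplus\fu(Y_i)$. The morphism
$V\to Y_i$ is dominant, so the image of $\pi_1(V)$ has finite index in
$\pi_1(Y_i)$, and $\fh$ projects onto $\fu(Y_i)$. Hence $\fh\cap\fu(Y_i)$ is an
ideal and a Hodge substructure of $\fu(Y_i)$. Put
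\[
\fv_i=\fu(Y_i)\big/\bigl(\fh\cap\fu(Y_i)\bigr),
\]
and let $a_i$ be the image of $a_{Y_i}$ in $\fq(\fv_i)$.

\smallskip
\emph{Step 1. The coordinates of $a_i\circ f_i$ are classical.}
By (H2), the tuple $(a_{Y_j}\circ f_j)_j$ takes values in $\fq(\fh)$. The map
$\fh\to\fv_i$ vanishes on the kernel of the projection
$\fh\to\bigoplus_{j\neq i}\fu(Y_j)$. So for each linear form $\lambda$ on
$\fq(\fv_i)$ there are linear forms $\lambda_j$ with
\[
\lambda(a_i\circ f_i)=\sum_{j\neq i}\lambda_j(a_{Y_j}\circ f_j).
\]
Thus the left-hand side is constant or is a component of an abelian relation.

\smallskip
\emph{Step 2. The monodromy of $\omega_i$ factors through $\fv_i$.}
The form $\omega_i$ is a flat connection on $Y_i$ with values in $\fn_i$. Its
monodromy gives a homomorphism $\mu_i:\fu(Y_i)_\C\to\fn_i$. By
(\ref{coalgebra}), $\fm=(P_1+\dots+P_d)^*$ is a Lie subalgebra of
$\bigoplus\fn_j$, and $\fm\cap\fn_i=0$. On $V$ the form
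$(\omega_1,\dots,\omega_d)$ takes values in $\fm$. Hence $\bigoplus\mu_j$ maps
$\fh$ into $\fm$, and $\mu_i$ vanishes on $\fh\cap\fu(Y_i)$.

\smallskip
We now fix $i$ and drop it from the notation. Let $Z$ be the connected component
of $Y\times_BY$ containing the diagonal. It is smooth and affine, with base
point $(y_0,y_0)$ and projections $p_1,p_2$ to $Y$. Composing $Y\to B$ with an
algebraic germ of a section through $y_0$, we get a germ
$\kappa:(Y,y_0)\to(Y,y_0)$ with
\[
\kappa\circ\kappa=\kappa,\qquad\kappa\circ p_1=\kappa\circ p_2 .
\]
The coordinates of $\kappa\circ f$ are algebraic over $e'$, so they are
classical. Moreover, for an algebraic germ $t$ on $(Y,y_0)$,
\begin{equation}\label{fibers}
\text{if $t\circ f$ is classical, then $t=t\circ\kappa$.}
\end{equation}
Indeed, by (\ref{minimal}) and Zariski density, $t$ is algebraic over $\C(B)$.
So it is locally constant on the fibers of $Y\to B$.

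\smallskip
\emph{Step 3. The homomorphisms $p_{1*},p_{2*}:\fu(Z)\to\fv$ coincide.}
Let $\fv=\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series.
Suppose that the two maps agree modulo $\gamma_m$ but not modulo $\gamma_{m+1}$.
Their difference modulo $\gamma_{m+1}$ has central values, so it kills brackets.
It is therefore a nonzero morphism of mixed Hodge structures
\[
H_1(Z,\Q)\longrightarrow\gamma_m/\gamma_{m+1}.
\]
Its image defines a nonconstant pointed morphism $\psi:Z\to G$ to a semiabelian
variety. Let $\bar a$ be the image of $a$ in $\fq(\fv/\gamma_{m+1})$. By (H2),
\begin{equation}\label{logpsi}
\log\psi(y,y')=\bar a(y)-\bar a(y').
\end{equation}
The coordinates of $\bar a\circ f$ are classical by Step 1, and those of
$\bar a\circ\kappa\circ f$ are classical by (H4). By step (d), so are the
coordinates of $\psi(f,\kappa\circ f)$. Applying (\ref{fibers}) to the
coordinates of $\psi(y,\kappa y)$, we get
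\[
\psi(y,\kappa y)=\psi(\kappa y,\kappa y)=0 .
\]
Hence $\bar a=\bar a\circ\kappa$. Now (\ref{logpsi}) shows that $\psi$ is
constant, a contradiction.

\smallskip
\emph{Step 4. For all $\eta\in P$ we have $p_1^*\eta=p_2^*\eta$.}
We argue by induction along the basis (\ref{triangular}). Suppose that the claim
holds for $\eta^1,\dots,\eta^{b-1}$, and put $\eta=\eta^b$. Then
$\alpha=p_1^*\eta-p_2^*\eta$ is closed. Project $\omega$ to the quotient of
$\fn$ dual to $\langle\eta^1,\dots,\eta^b\rangle$. Its two pullbacks to $Z$
differ by $\alpha$ times a nonzero central element. So their monodromies differ
by the periods of $\alpha$. By Steps 2 and 3 the monodromies are equal. Hence
$\alpha=dh$ for a regular function $h$ on $Z$.

The germ $t(y)=h(y,\kappa y)$ is algebraic, and $dt=\eta-\kappa^*\eta$. Since
$f^*\eta=\pi(\eta)=0$, we have
\[
d(t\circ f)=-(\kappa\circ f)^*\eta .
\]
So $t\circ f$ is classical by step (c), and $t=t\circ\kappa$ by (\ref{fibers}).
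Thus $\eta=\kappa^*(\eta+dt)$. This gives $p_1^*\eta=p_2^*\eta$ near the base
point, and hence on $Z$.

\smallskip
Finally, evaluate Step 4 at a point of the diagonal on a vector $(v,0)$, where
$v$ is tangent to a fiber of $Y\to B$. We get $\eta(v)=0$. This means that
$\eta\in l\,\Omega_{e'}$.
\end{proof}

\subsection{The Main Theorem}

We can now account for all algebraic relations on the web.

\begin{theorem}\label{main}
Let $W$ be a web with pairwise independent foliations, and let $k_i\subset K_i$
be finitely generated fields. After shrinking $M$, there are classical fields
$e_i\subset K_i$ such that, with $E=e_1\cdots e_d$,
\begin{equation}\label{inequality}
\sum_i\trdeg(k_ie_i/e_i)-\trdeg(k_1\cdots k_dE/E)\leq c-r .
\end{equation}
\end{theorem}

\begin{proof}
Fix $r$ abelian relations that are independent in $\mathcal C$. Among all
smaller balls and all classical $e_i$ containing their components, make a choice
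that minimizes $\sum\trdeg(k_ie_i/e_i)$. Write $e=(e_i)$ and $ke=(k_ie_i)$. The
left-hand side of (\ref{inequality}) equals
\[
\df(ke)-\df(e)=\dim_FR(ke)/R(e).
\]

Apply Propositions \ref{nilpotent} and \ref{descent} to $Q_0=Q\cap R(ke)$. We
get classical $e_i'\supset e_i$ with $Q_0\subset\bigoplus F\Omega_{e_i'}$. By
minimality, $k_ie_i$ and $e_i'$ are algebraically independent over $e_i$. Hence
$F\Omega_{k_ie_i}\cap F\Omega_{e_i'}=F\Omega_{e_i}$, and $Q_0\subset R(e)$. By
(\ref{exact}), $R(ke)/R(e)$ embeds in $\mathcal C/\pi R(e)$. The space $R(e)$
contains the tuples $(\delta h_i)$ of the chosen abelian relations, so
$\dim\pi R(e)\geq r$.
\end{proof}

\begin{corollary}\label{one}
Let the foliations be pairwise independent. Any $c-r+1$ elements of $K_1$ that
are algebraic over $K_2\cdots K_d$ are, after shrinking, algebraically dependent
over a classical subfield of $K_1$. If $r=c$, every such element is classical.
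\end{corollary}

\begin{proof}
Let the elements generate $k_1$, and choose $k_2,\dots,k_d$ so that $k_1$ is
algebraic over $k_2\cdots k_d$. Then (\ref{inequality}) gives
$\trdeg(k_1e_1/e_1)\leq c-r$.
\end{proof}

\textbf{Example 3} A web of parallel linear subspaces has $r=c$. So does every
planar web of maximal rank, since equality in Bol's bound forces $r=d-2$ (see
\cite{PP}). For the web $x,y,x+y$, the addition formulas for the Weierstrass
functions $\wp$ and $\zeta$ illustrate steps (d) and (c).

\medskip
\textbf{Remark.} When two foliations share a first integral, Theorem
\ref{rankzero} still applies, but we do not claim a description of all
relations.

\section{The Gronwall Problem}

\subsection{Webs with Algebraic Leaves}

We say that $W$ \emph{has algebraic leaves} in the coordinates
$x=(x_1,\dots,x_n)$ if every leaf lies in an algebraic subvariety of the same
dimension. The leaves may depend transcendentally on their parameters. Let
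$s_x:T^*\to\Omega$ be the $F$-linear section of $\pi$ with
$s_x(dx_m)=\delta x_m$.

\begin{lemma}\label{section}
If $W$ has algebraic leaves in the coordinates $x$, then
$s_x(T_i^\perp)\subset F\Omega_{K_i}$ after shrinking $M$.
\end{lemma}

\begin{proof}
Choose a subset $y$ of the $x_m$ such that $(u_i,y)$ are coordinates on a small
polydisc. On each leaf, any other coordinate $x_m$ is an algebraic function of
$y$. Consider the values of $u_i$ for which the monomials in $(y,x_m)$ of degree
at most $\ell$ are linearly dependent on the leaf. This is a rank condition on
their Taylor coefficients in $y$, so it defines an analytic set. By Baire's
theorem it holds identically for some $\ell$. Cramer's rule then gives a linear
relation with coefficients in $K_i$. So $x_m$ is algebraic over $K_i(y)$.

Thus for $\nu\in T_i^\perp$ we can write $s_x(\nu)=\xi+\sum c_a\,\delta y_a$
with $\xi\in F\Omega_{K_i}$. Applying $\pi$, we get
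$\sum c_a\,dy_a\in T_i^\perp$. Hence all $c_a$ vanish.
\end{proof}

In particular, $s_x$ embeds $\mathcal C$ in some $R(k)$. So the bound $c$ of
Theorem \ref{rankzero} is attained by every web of rank zero with algebraic
leaves.

\begin{theorem}\label{algebraic}
Let $W$ be a web of rank zero such that any $d-1$ of the spaces $T_i^\perp$ span
$T^*$. If $W$ has algebraic leaves in two coordinate systems $x$ and $x'$, then
the map $x'=\phi(x)$ is algebraic.
\end{theorem}

\begin{proof}
By Lemma \ref{section}, $\beta=s_x-s_{x'}$ maps $T_i^\perp$ to $N_i$. So it maps
$\mathcal C$ to $Q$, which is zero by Theorem \ref{rankzero}. By assumption,
every element of $T_i^\perp$ is a component of an element of $\mathcal C$. Hence
$\beta=0$, and $\delta x_m'=s_x(dx_m')\in F\Omega_{\C(x)}$. This means that
$x_m'$ is algebraic over $\C(x)$.
\end{proof}

\subsection{Linear Webs}

\begin{theorem}\label{projective}
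In the setting of Theorem $\ref{algebraic}$, suppose that the leaves of one
foliation are pieces of $p$-planes, $0<p<n$, in both coordinate systems. Suppose
also that in the coordinates $x$ they form a Zariski dense subset of the
Grassmannian of $p$-planes in $\mathbb P^n$. Then $\phi$ is projective.
\end{theorem}

\begin{proof}
Put $S_x(v)=(d\phi_x)^{-1}d^2\phi_x(v,v)$. If $\Pi$ is the tangent space of the
leaf at $x$, then $S_x(\Pi)\subset\Pi$. By Theorem \ref{algebraic}, this
condition on a pair $(x,\Pi)$ is given by algebraic germs. The pairs coming from
the foliation are Zariski dense among all pointed $p$-planes. So the condition
holds for every $\Pi$, and $v\wedge S_x(v)=0$ for all $v$. Thus $\phi$ takes all
lines to lines, and it is projective.
\end{proof}

In the plane the density assumption can be removed.

\begin{corollary}
An analytic nonparallelizable planar $3$-web has at most one analytic
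linearization up to projective transformations.
\end{corollary}

\begin{proof}
Such a web has rank zero. Suppose that two linearizations $x,x'$ differ by a
nonprojective map $\phi$. Let $\ell_i$ and $\ell_i'$ be the $i$-th leaf through
a variable point, viewed as a line in the two systems. By Theorem
\ref{projective}, applied to $\phi$ and $\phi^{-1}$, both vary in algebraic
curves. By Theorem \ref{algebraic} they are therefore algebraic functions of
$x$. So $k_i=\C(\ell_i,\ell_i')\subset K_i$ is the function field of a smooth
projective curve $\Gamma_i$. The field $k_1k_2$ contains $x$ and $x'$, and
$k_1k_2k_3$ is finite over it.

Let $\tau$ be an embedding of $k_1k_2k_3$ over $k_1k_2$ into the meromorphic
functions on a smaller ball. Then $\tau\ell_3$ and $\tau\ell_3'$ define a
foliation that is straight in both systems. It differs from the first two
foliations, because $\tau k_3$ is algebraically independent of $k_1$ and of
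$k_2$. The nonzero cubic form $v\wedge S_x(v)$ has at most three roots, so it is
the third foliation. Hence $\tau$ is the identity and $k_3\subset k_1k_2$. The
same holds with the indices permuted.

We obtain a rational map $\mu:\Gamma_1\times\Gamma_2\to\Gamma_3$ that is
birational in each variable. So the three curves are isomorphic and have
infinitely many automorphisms. If they are elliptic, then
$\mu(s,t)=\mu_1(s)+\mu_2(t)$. If they are rational, then $\mu(s,\cdot)$ is the
M\"obius map with matrix $A+sB$, and we may take $A=I$. Putting $B$ in Jordan
form gives $\mu=t+\lambda(s)$ or $\mu=t\lambda(s)$. In each case the web has an
abelian relation, a contradiction.
\end{proof}

\textbf{Example 4} In higher codimension the density assumption cannot simply be
dropped. Let $W$ be a linear nonparallelizable planar $3$-web. The products of
corresponding leaves form a $3$-web of $2$-planes in $\C^2\times\C^2$. It has
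rank zero, as one sees by restricting an abelian relation to the slices. Apply a
nonaffine projective map to one factor and the identity to the other. This keeps
the web linear. The resulting map is algebraic but not projective.

\section{The Converse of Abel's Theorem}

Let $\Gamma_1,\dots,\Gamma_d$ be germs of smooth analytic curves in
$\mathbb P^n$, $n\geq2$. Suppose that they meet a hyperplane transversally at
distinct points that span it. Sending a nearby hyperplane to its point on
$\Gamma_i$ defines a $d$-web of codimension one with $c=d-n$. The coordinates of
the $d$ points satisfy $d-n$ relations, which say that the points lie in a
hyperplane.

\begin{theorem}\label{abel}
Let $f_i$ be a tuple of meromorphic functions on $\Gamma_i$ that includes the
coordinates. Suppose that on the hyperplane sections the values
$f_1,\dots,f_d$ satisfy more than $d-n$ independent algebraic relations, in the
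sense of the defect. Then, for some $m\geq3$, there is an algebraic curve of
degree $m$ containing $m$ of the germs.
\end{theorem}

\begin{proof}
By Theorem \ref{rankzero} there is an abelian relation. Let $m$ be the number of
its nonconstant components. The foliations are distinct, so $m\geq3$. The
differentials of these components are nonzero $1$-forms on $m$ germs whose sum
over the hyperplane sections vanishes. By the classical converse of Abel's
theorem (\cite{Gri}, \cite[Chapter 4]{PP}), these germs lie on an algebraic
curve of degree $m$.
\end{proof}

\end{document}
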